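\documentclass[11pt]{article}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\newtheorem{mydef}{Definition}[section]
\newtheorem{thm}[mydef]{Theorem}
\newtheorem{prop}[mydef]{Proposition}
\newtheorem{cor}[mydef]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newtheorem{claim}[mydef]{Claim}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\Qb}{\breve{\mathbb{Q}}_p}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fX}{\mathfrak{X}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Spec}{Spec}
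\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dev}{dev}

\title{Rapoport-Zink uniformization for non-arithmetic ball quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a $p$-adic uniformization for every compact ball quotient of dimension $n\ge 2$, arithmetic or not, at a set of primes of positive density. The completion of an integral model along its supersingular locus is the quotient of a covering of the unitary Rapoport-Zink space by a closed subgroup $H$ of a $p$-adic unitary group. We show that $H$ detects arithmeticity: it is a lattice if the ball quotient is arithmetic, and an open subgroup of finite index if it is not. We also extend the Eichler-Deuring mass formula to these varieties.
\end{abstract}

\tableofcontents

\section*{Introduction: Uniformization without arithmeticity}
\addcontentsline{toc}{section}{Introduction: Uniformization without arithmeticity}

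Our aim is to uniformize $p$-adically a class of varieties with no Hecke symmetry, and to determine the group that appears.

\subsection*{Shimura varieties and K3 surfaces}
\addcontentsline{toc}{subsection}{Shimura varieties and K3 surfaces}

By a theorem of Rapoport and Zink (\cite{RZ}, Theorem 6.30), the completion of a Shimura variety of PEL type along its basic locus is a finite union of quotients
\begin{equation}\label{classical}
\Lambda\backslash\cN,
\end{equation}
where $\cN$ is a moduli space of $p$-divisible groups and $\Lambda$ is a discrete subgroup of a $p$-adic Lie group $J$. Kreutz \cite{Kreutz} found uniformizations of this shape for the moduli spaces of polarized K3 surfaces and of cubic fourfolds, by locating them as open subsets of orthogonal Shimura varieties. In all these cases $\Lambda$ is known in advance. It is a $p$-arithmetic group of self-isogenies, and it exists because the complex uniformizing group is arithmetic.

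A complex uniformization, however, does not need arithmeticity. One may therefore ask what becomes of (\ref{classical}) for the quotient of a Hermitian symmetric domain by an arbitrary irreducible lattice. By Margulis' arithmeticity theorem, the only new case is the ball.

\subsection*{Ball quotients}
\addcontentsline{toc}{subsection}{Ball quotients}

Let $n\ge2$, let $\Gamma\subset SU(n,1)$ be a torsion-free cocompact lattice, and let $X=\Gamma\backslash\BB$ be the quotient of the complex $n$-ball. Non-arithmetic examples exist for $n=2$ (\cite{Mostow}, \cite{DM}, \cite{DPP}). Their existence in large dimension is a well-known open problem.

Write $k=\bar{\mathbb{F}}_p$ and $W=W(k)$. A \emph{versal model} of $X$ is a smooth projective model $\cX$ over $W$ together with a unitary $p$-divisible group of signature $(1,n)$ which is a universal deformation at every point and induces the uniformizing connection (Definition \ref{defversal}).

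\begin{thm}[cf. Theorem \ref{existence}]\label{introA}
The variety $X$ has a versal model at every prime in a set of positive density.
\end{thm}

The supersingular locus $Z\subset\cX_k$ of a versal model is non-empty and connected. Let $\fX$ be the completion of $\cX$ along $Z$. Let $\cN$ be the connected unitary Rapoport-Zink space of signature $(1,n)$, and $J$ the projective unitary group over $\QQ_p$ that acts on it.

\begin{thm}[cf. Theorem \ref{uniformization}]\label{introB}
Every versal model determines a closed subgroup $H\subset J$, up to conjugacy, and a uniformization
$$\fX\cong H\backslash\widetilde{\cN}.$$
Here $\widetilde{\cN}\to\cN$ is an $H$-equivariant surjection which is pro-finite \'etale over every closed subscheme of finite type. It is finite \'etale if and only if $H$ is discrete.
\end{thm}

We call $H$ the \emph{holonomy group}. Our main result describes it.

\begin{thm}[cf. Theorems \ref{dichotomy}, \ref{criterion} and Proposition \ref{converse}]\label{introC}
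\textnormal{ }
\begin{enumerate}[(i)]
\item If $\Gamma$ is not arithmetic, the holonomy group of every versal model of $X$ is open and of finite index in $J$.
\item If $\Gamma$ is arithmetic, the primes and the models in Theorem \ref{introA} can be chosen so that the holonomy group is always a lattice in $J$.
\end{enumerate}
In particular, $\Gamma$ is arithmetic if and only if the covering $\widetilde{\cN}\to\cN$ is finite for one versal model at one prime.
\end{thm}

Some numerical consequences of (\ref{classical}) survive in the non-arithmetic case.

\begin{prop}[cf. Proposition \ref{mass}]
The number of superspecial points of any versal model of $X$ is
$$\frac{|\chi(X)|}{n+1}\cdot\frac{p^{n+1}+(-1)^n}{p+1},$$
where $\chi(X)$ is the topological Euler characteristic.
\end{prop}

\begin{rem}
\begin{enumerate}[(i)]
\item Theorem \ref{introC} reverses Margulis' dichotomy for the commensurator of $\Gamma$, which is dense in the arithmetic case and discrete otherwise.
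\item The covering $\widetilde{\cN}\to\cN$ can be non-trivial because the components of $\cN_{red}$ need not be simply connected. For $n=2$ they are Fermat curves of degree $p+1$.
\item We do not decide whether non-arithmetic lattices exist in large dimension. For cocompact lattices, Theorem \ref{introC} turns this into a finiteness question about $\widetilde{\cN}\to\cN$, which we cannot answer. Lattices with cusps are not treated.
\end{enumerate}
\end{rem}

\subsection*{Method and earlier work}
\addcontentsline{toc}{subsection}{Method and earlier work}

Esnault and Groechenig (\cite{EG}, \cite{EG2}) proved, using the Higgs-de Rham flow of Lan, Sheng and Zuo \cite{LSZ}, that Frobenius permutes the rigid connections on a variety. Theorem \ref{introA} rests on their argument. What we add is that, for suitable $p$, the permutation is duality. For the periodicity of the uniformizing Higgs bundle of a curve, see \cite{KS}.

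Theorem \ref{introB} imitates the developing map of a geometric structure. It uses the torsor of quasi-isogenies of Caraiani and Scholze \cite{CS}, and the description of $\cN$ by Vollaard and Wedhorn \cite{VW}. Counting sheets of the developing map gives a finite invariant measure on $J/H$, so that $H$ is discrete or open. If it is discrete, the Hecke correspondences at $p$ act on the tube of $Z$. We show that they are algebraic, because $Z$ is cut out by at most $n-1$ ample divisors, and conclude by Margulis' commensurator theorem.

These divisors are Hasse invariants, of the kind constructed in general in \cite{GK}. For Picard modular surfaces the mass formula appears in \cite{dSG}. The idea of recognizing Shimura curves from their reduction goes back to Ihara \cite{Ihara}; see \cite{Mochizuki} and \cite{Krishnamoorthy} for versal families over curves. A different arithmeticity criterion for ball quotients, in terms of totally geodesic subvarieties, is due to Bader-Fisher-Miller-Stover \cite{BFMS} and Baldi-Ullmo \cite{BU}.

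\section{Versal models of ball quotients}

We define versal models and construct them. Throughout, $p$ is odd and $N=n+1$. We write $\sigma$ for the Frobenius of $W$, $\Qb=W[\frac1p]$, and $C$ for a completed algebraic closure of $\Qb$.

\subsection{Ball quotients and unitary $p$-divisible groups}

The ball $\BB\subset\mathbb{P}^n(\CC)$ is the set of negative lines for a Hermitian form of signature $(n,1)$ on $\CC^N$. The standard representation of $\Gamma$ defines a flat bundle $(M,\nabla)$ on the smooth projective variety $X$, with a tautological line subbundle $L\subset M$. We call $(M,\nabla,L)$ the \emph{uniformizing triple}. Its Kodaira-Spencer map
\begin{equation}\label{KS}
T_X\to\Hom(L,M/L)
\end{equation}
is an isomorphism. Hence $\omega_X\cong L^{N}\otimes(\det M)^{-1}$, and $L$ is ample. In a local horizontal frame of $M$, the line $L$ defines a map to $\mathbb{P}^n$. Up to an element of $PGL_N(\CC)$, this map is a local inverse of $\BB\to X$.

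The group $\Gamma$ is Zariski dense in $SL_N$ by Borel's density theorem, and $H^1(\Gamma,\mathfrak{sl}_N(\CC))=0$ by Weil's rigidity theorem \cite{Weil}. We will use the following criterion.

\begin{thm}[Margulis, \cite{Margulis}, Chapter IX]\label{margulis}
If $\Gamma$ is not arithmetic, then it has finite index in its commensurator in $PU(n,1)$.
\end{thm}

Let $S$ be a $p$-adic formal $W$-scheme. By a \emph{unitary $p$-divisible group} over $S$ we mean a $p$-divisible group of height $2N$, with an action of $\ZZ_{p^2}$ of signature $(1,n)$, and a principal polarization whose Rosati involution is conjugation on $\ZZ_{p^2}$. Isomorphisms and quasi-isogenies of such objects are required to respect the action and the polarization. The action splits the value on $S$ of the contravariant Dieudonn\'e crystal as $M\oplus M^\vee$, with $M$ of rank $N$. The Hodge filtration is $L\oplus L^\perp$ for a line subbundle $L\subset M$.

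\begin{mydef}\label{defversal}
A \emph{versal model} of $X$ at $p$ is a smooth projective $W$-scheme $\cX$ with a unitary $p$-divisible group $\cG$ on its $p$-adic completion, whose triple $(M,\nabla,L)$, algebraized over $\cX$, has the following properties:
\begin{enumerate}[(i)]
\item the Kodaira-Spencer map $T_{\cX/W}\to\Hom(L,M/L)$ is an isomorphism;
\item $L$ is ample;
\item for some field isomorphism $C\cong\CC$, we have $\cX_C\cong X$, and $(M,\nabla,L)$ becomes the uniformizing triple up to a twist by a flat line bundle.
\end{enumerate}
\end{mydef}

The Chern classes of $M$ are numerically trivial, since $M$ is flat in characteristic $0$. In particular $\omega_{\cX/W}$ is ample. By Grothendieck-Messing theory, the deformation space of $\cG_x$, for $x\in\cX(k)$, is formally smooth over $W$ with tangent space $\Hom(L_x,M_x/L_x)$. Condition (i) therefore says:
\begin{equation}\label{versal}
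\textnormal{$\cG$ is the universal deformation of $\cG_x$ over $\widehat{\mathcal{O}}_{\cX,x}$, for every $x\in\cX(k)$.}
\end{equation}

\subsection{Rigid connections modulo $p$}\label{spread}

Let $(M_i)_{i\in I}$ represent the isomorphism classes of irreducible flat bundles of rank $N$ on $X$ with trivial determinant and $H^1_{dR}(X,\End^0M_i)=0$. Their monodromy representations $\rho_i:\Gamma\to SL_N(\CC)$ are isolated points of the character variety, so $I$ is finite. The uniformizing bundle is one of the $M_i$. Define $i^\vee$ by $M_{i^\vee}\cong M_i^\vee$.

By Simpson (\cite{Simpson}, Lemma 4.5 and Corollary 2.3), each $M_i$ underlies a polarized complex variation of Hodge structure. The graded Higgs bundles $E_i$ are stable, pairwise non-isomorphic, and satisfy $H^1_{Higgs}(X,\End^0E_i)=0$. By irreducibility the Hodge filtration has no gaps, and we number it so that $\Fil^0=M_i\neq\Fil^1$ and $\Fil^N=0$. For the uniformizing bundle, $\Fil^1=L$.

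The group $\mathrm{Aut}(\CC)$ permutes the $\rho_i$, so their traces generate a finite Galois extension $\mathbb{E}$ of $\QQ$. Each $\rho_i$ preserves a non-degenerate Hermitian form. Thus complex conjugation $c\in\mathrm{Gal}(\mathbb{E}/\QQ)$ satisfies
\begin{equation}\label{conj}
c(\tr\rho_i(\gamma))=\tr\rho_i(\gamma^{-1})\qquad(i\in I,\ \gamma\in\Gamma),
\end{equation}
and is therefore central. Let $\mathcal{P}$ be the set of primes that are unramified in $\mathbb{E}$ with Frobenius $c$. It has density $1/[\mathbb{E}:\QQ]$.

Spread out $X$, the ample bundle $L$, the isomorphism (\ref{KS}), and the filtered flat bundles $M_i$ with their trivial determinants, over a smooth finitely generated $\ZZ$-algebra $A\subset\CC$. After localizing $A$, the following hold at each geometric point $s$ of $\Spec A$.
\begin{enumerate}[(a)]
\item The $E_{i,s}$ are slope stable and pairwise non-isomorphic. The groups $H^1_{Higgs}(\End^0E_{i,s})$ and $H^1_{dR}(\End^0M_{i,s})$ vanish.
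\item Every slope stable flat bundle of rank $N$ on $X_s$ with trivial determinant, the Hilbert polynomial of $\mathcal{O}^N$, and $H^1_{dR}(\End^0)=0$, is one of the $M_{i,s}$.
\end{enumerate}
The conditions in (a) are open. For (b), Langer's boundedness theorem (\cite{Langer}, Theorem 1.1) shows that all the bundles in question occur in a family over an $A$-scheme of finite type. The counterexamples to (b) form a constructible subset of it, which does not meet the generic fiber.

For all large $p$ there is an injective homomorphism $A\to W$: lift a $k$-point of $\Spec A$ so that a system of \'etale coordinates takes algebraically independent values. Fix one, together with an isomorphism $C\cong\CC$ of $A$-algebras, and put $\cX=X_W$. We assume $p>2N$.

For a local lift $F$ of Frobenius to the $p$-adic completion of $\cX$, set
$$\Phi(M_i):=\sum_jp^{-j}F^*\Fil^jM_i\subset F^*M_i[\tfrac1p].$$
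By the Taylor formula and Griffiths transversality these glue to a flat bundle (\cite{Faltings}, \S II). Its reduction modulo $p$ is the inverse Cartier transform $C^{-1}(E_{i,k})$ of Ogus and Vologodsky, cf. \cite{LSZ}. The next statement is a special case of the results of \cite{EG}; we include the short proof.

\begin{prop}[Esnault-Groechenig]\label{perm}
There is a permutation $\tau$ of $I$ such that $\Phi(M_i)\cong M_{\tau(i)}$ for all $i$.
\end{prop}

\begin{proof}
The functor $C^{-1}$ is an exact equivalence between Higgs sheaves and flat sheaves that are nilpotent of level $<p$. Since $p>2N$, it commutes with forming $\End^0E_{i,k}$ and preserves its first cohomology (\cite{OV}, Theorem 2.8 and Corollary 2.27). Moreover $C^{-1}(E)$ and $F^*E$ have the same class in $K$-theory. Hence $C^{-1}(E_{i,k})$ is stable and has the Hilbert polynomial of $\mathcal{O}^N$. The determinant of $\Phi(M_i)$ is a power of $p$ times $F^*\det M_i$, so it is trivial.

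By (a) and (b), $C^{-1}(E_{i,k})\cong M_{\tau(i),k}$ for some $\tau(i)$, and $\tau$ is injective. Rescale the isomorphism so that it respects determinants. The obstructions to lifting it through the rings $W/p^m$ lie in $H^1_{dR}(\End^0M_{\tau(i),k})=0$.
\end{proof}

\subsection{The action of Frobenius}

To compute $\tau$, we transport it to the Betti side, where it acts on coefficients.

\begin{prop}\label{dual}
If $p\in\mathcal{P}$, then $\tau(i)=i^\vee$ for all $i\in I$.
\end{prop}

\begin{proof}
The isomorphisms of Proposition \ref{perm} make $\mathbb{D}=\bigoplus_iM_i$ a Fontaine-Laffaille module with weights in $[0,N-1]$. It has an action of the finite \'etale $\ZZ_p$-algebra
$$O=\{(a_i)\in W^I\,|\,a_{\tau(i)}=\sigma(a_i)\}.$$
Faltings' functor (\cite{Faltings}, Theorem 2.6 and \S V(f)) gives a crystalline, hence de Rham, $\QQ_p$-local system $\LL$ on $\cX_{\Qb}$ with an $O$-action, whose associated flat bundle is $\mathbb{D}[\frac1p]$. Let $f$ be the order of $\tau$, let $pr_i:O\to\QQ_{p^f}$ be the projections, and put $\LL_i=\LL\otimes_{O,pr_i}\QQ_{p^f}$. This local system has rank $N$.

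Apply the de Rham comparison theorem (\cite{Scholze}, Theorem 8.4) to $\LL^\vee\otimes\LL$ and take eigenspaces for $O\otimes O$. We obtain
\begin{equation}\label{comparison}
\dim H^a_{\acute{e}t}(\cX_C,\LL_i^\vee\otimes\LL_j)=\dim H^a_{dR}(X,M_i^\vee\otimes M_j).
\end{equation}
The same holds for $\LL_i\otimes\LL_j$ and for $\det\LL_i$.

The restriction of $\LL$ to $\cX_C$ is semisimple. Indeed, its socle descends to an $O$-stable subsystem $\LL'\subset\LL$ on $\cX_{\Qb}$ with $\LL'_i\ne0$ for every $i$. A subsystem of a de Rham local system is de Rham (cf. \cite{LZ}), so $\LL'$ defines an $O$-stable flat subbundle of $\mathbb{D}[\frac1p]$ whose $i$-th component has the rank of $\LL'_i$. The $M_i$ are irreducible, so $\LL'=\LL$.

Since $\pi_1(\cX_C)$ is the profinite completion of $\Gamma$, each $\LL_i$ gives a semisimple representation $r_i$ of $\Gamma$. By (\ref{comparison}) and its variants, $r_i$ is absolutely irreducible, has trivial determinant, and satisfies $H^1(\Gamma,\End^0r_i)=0$. Under any isomorphism $\bar\QQ_p\cong\CC$ it is therefore one of the $\rho_j$. As $p\in\mathcal{P}$, the automorphism $\sigma$ acts on its traces as $c$. From $pr_{\tau(i)}=\sigma\circ pr_i$ and (\ref{conj}) we get
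$$\tr r_{\tau(i)}(\gamma)=\sigma(\tr r_i(\gamma))=\tr r_i(\gamma^{-1}).$$
So $r_{\tau(i)}\cong r_i^\vee$, and $\LL_i\otimes\LL_{\tau(i)}$ has a non-zero section on $\cX_C$. By comparison, $M_i\otimes M_{\tau(i)}$ has a non-zero horizontal section. This forces $\tau(i)=i^\vee$.
\end{proof}

\begin{thm}\label{existence}
The variety $X$ has a versal model at all but finitely many $p\in\mathcal{P}$.
\end{thm}

\begin{proof}
Let $(M,\nabla,L)$ be the model of the uniformizing triple over $\cX$. Propositions \ref{perm} and \ref{dual} give an isomorphism $\varphi:\Phi(M)\to M^\vee$. Filter $M^\vee$ by $\Fil^1=L^\perp$. The dual of the lattice $\Phi(M)$ is then $p\,\Phi(M^\vee)$, so
$$\varphi':=-p\,(\varphi^\vee)^{-1}:\Phi(M^\vee)\to M$$
is an isomorphism as well. Together, $\varphi$ and $\varphi'$ make $M\oplus M^\vee$ a Fontaine-Laffaille module with weights in $[0,1]$. For $p>2$, such a module is the filtered Dieudonn\'e crystal of a $p$-divisible group $\cG$, and this is an anti-equivalence of categories (\cite{Faltings}, Theorem 7.1).

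Let $a\in\ZZ_{p^2}$ act by $a$ on $M$ and by $\sigma(a)$ on $M^\vee$. This action commutes with Frobenius. The perfect alternating form
$$\langle(m,l),(m',l')\rangle=l'(m)-l(m')$$
is horizontal, makes $L\oplus L^\perp$ isotropic, and is multiplied by $p$ under Frobenius by the choice of $\varphi'$. The adjoint of $a$ is $\sigma(a)$. Thus $\cG$ is a unitary $p$-divisible group. The conditions of Definition \ref{defversal} hold by construction.
\end{proof}

\section{The supersingular locus}

From now on $(\cX,\cG)$ is any versal model of $X$. We cut out its supersingular locus by Hasse invariants, and deduce that formal sections along it are algebraic.

\subsection{Hasse invariants}

Let $G$ be a unitary $p$-divisible group over a perfect $k$-algebra $R$. Write its Dieudonn\'e module over $W(R)$ as $D_0\oplus D_1$, where $D_0/pD_0=M$. The operators $F$ and $V$ exchange the two summands, and $P:=VD_1\subset D_0$ is the preimage of $L$. Put $u=p^{-1}V^2$, so that $puD_0\subset P$. Consider the conditions
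$$(S_r)\qquad u^jP\subset D_0\quad\textnormal{for }0\le j\le r.$$
The condition $(S_0)$ always holds. If $(S_{r-1})$ holds, then
$$pu^rP\subset puD_0\subset P,\qquad pu^r(pD_0)\subset pu^{r-1}P\subset pD_0.$$
So $pu^r$ induces a $\sigma^{-2r}$-linear endomorphism $h_r$ of $L=P/pD_0$, which we view as a section of $L^{p^{2r}-1}$. It vanishes if and only if $(S_r)$ holds. Set $e=\lfloor N/2\rfloor$, and note that $e\le n-1$.

\begin{prop}\label{hasse}
Over an algebraically closed field, the following are equivalent: $G$ is supersingular; $(S_r)$ holds for all $r$; $(S_e)$ holds.
\end{prop}

\begin{proof}
The group $G$ is supersingular if and only if all slopes of $u$ on $D_0[\frac1p]$ are zero. These slopes are symmetric about zero, since $D_1[\frac1p]$ is dual to $D_0[\frac1p]$ and $V$ exchanges the two, commuting with $u$. If all $(S_r)$ hold, the powers of $u$ are bounded. The slopes are then non-negative, hence zero.

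Otherwise, let $r$ be minimal such that $(S_r)$ fails. Then $pu^r$ preserves the lattice $P$ and is bijective on its quotient $L$. So the least slope of $pu^r$ is $0$, and that of $u$ is $-1/r$. In particular $G$ is not supersingular. Each of the slopes $\pm1/r$ has multiplicity at least $r$, whence $r\le e$.
\end{proof}

\begin{cor}\label{equations}
The supersingular locus $Z\subset\cX_k$ is the common zero set of $e$ sections of positive powers of $L$.
\end{cor}

\begin{proof}
Let $Z_r$ be the set of points where $(S_r)$ holds. Suppose that $Z_{r-1}$ is closed, and give it the reduced structure. On its perfection the sections $h_1,\dots,h_{r-1}$ vanish in turn, so $h_r$ is defined there, with zero set $Z_r$. A power of $h_r$ descends to $Z_{r-1}$. Since $L$ is ample, a further power extends to $\cX_k$. We conclude by induction, as $Z=Z_e$.
\end{proof}

\subsection{Formal sections}

Give $Z$ the reduced structure, and let $\fX$ be the completion of $\cX$ along $Z$. Fix a very ample power $\cL$ of $\omega_{\cX/W}$ with $H^1(\cX,\cL^j)=0$ for all $j\ge1$.

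\begin{prop}\label{lefschetz}
The scheme $Z$ is non-empty and connected, and $H^0(\cX,\cL^j)=H^0(\fX,\cL^j)$ for all $j\ge1$.
\end{prop}

\begin{proof}
By Corollary \ref{equations}, $Z$ is non-empty and its complement in $\cX_k$ is a union of $e$ affine open subsets. The complement therefore has coherent cohomological dimension at most $e-1\le n-2$. Under this hypothesis, Hartshorne's theorem (\cite{Hartshorne}, Theorem III.3.4) asserts that $H^0(\cX_k,\mathcal{F})=H^0(\fX_k,\mathcal{F})$ for every vector bundle $\mathcal{F}$ on $\cX_k$. The case $\mathcal{F}=\mathcal{O}$ shows that $Z$ is connected.

The module $B=H^0(\fX,\cL^j)$ is $p$-torsion-free and $p$-adically separated. Moreover $B/pB$ embeds in $H^0(\fX_k,\cL^j)=H^0(\cX,\cL^j)/p$. So the map from the finite free $W$-module $H^0(\cX,\cL^j)$ to $B$ is an isomorphism modulo $p$, and hence an isomorphism.
\end{proof}

\subsection{The mass formula}

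A point of $\cX(k)$ is \emph{superspecial} if $FD_1=VD_1$ in its Dieudonn\'e module.

\begin{prop}\label{mass}
The number of superspecial points is
$$\frac{|\chi(X)|}{n+1}\cdot\frac{p^{n+1}+(-1)^n}{p+1}.$$
\end{prop}

\begin{proof}
On $\cX_k$, Frobenius identifies the pullback $F^*(M^\vee/L^\perp)=L^{-p}$ with a horizontal line subbundle of $M$. The superspecial points are the zeros of the resulting map $L^{-p}\to M/L$. The derivative of this map at a zero is, up to sign, the Kodaira-Spencer isomorphism. So the zeros are isolated and reduced.

Let $\ell=c_1(L)$. Numerically $c(M/L)=(1+\ell)^{-1}$, so the number of zeros is
$$c_n(L^p\otimes M/L)=\sum_{i=0}^n(-1)^ip^{n-i}\,\ell^n.$$
Finally $c(T_X)=(1-\ell)^{n+1}$ gives $|\chi(X)|=(n+1)\,\ell^n$.
\end{proof}

\section{The $p$-adic developing map}

In this section we compare $\fX$ with the Rapoport-Zink space. Since $\cX$ solves no moduli problem, the usual map from the Rapoport-Zink space to $\fX$ is not available. We construct instead a map in the other direction, defined on a covering of $\fX$.

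\subsection{The unitary Rapoport-Zink space}

We recall some facts from \cite{RZ}, \cite{Vollaard} and \cite{VW}. There is a unitary $p$-divisible group $\XX$ over $\mathbb{F}_{p^2}$ with $F^2=V^2=p$. Over an algebraically closed field, every supersingular unitary $p$-divisible group admits a quasi-isogeny from $\XX$. The group $U$ of self-quasi-isogenies of $\XX$ is the unitary group of an $N$-dimensional Hermitian space over $\QQ_{p^2}$, which is isotropic because $N\ge3$. Its center $U(1)$ consists of automorphisms of $\XX$. We set $J=U/U(1)$.

Let $\cN$ be the formal scheme over $W$ classifying pairs $(G,\rho)$, where $G$ is a unitary $p$-divisible group and $\rho:\XX\to G$ is a quasi-isogeny modulo $p$. It is separated, formally smooth and locally formally of finite type, and $J$ acts on it. By (\cite{VW}, Theorem A and Corollary C), $\cN_{red}$ is connected, and its irreducible components are smooth projective Deligne-Lusztig varieties of dimension $\lfloor n/2\rfloor$.

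Call a closed subscheme $Y\subset\cN$ \emph{bounded} if it is of finite type over $W$. The space $\cN$ is the filtered union of its connected bounded subschemes. On a bounded $Y$, both $p^a\rho$ and $p^a\rho^{-1}$ lift to isogenies for some $a$. Hence $Y$ is fixed pointwise by an open subgroup of $J$.

\subsection{The torsor of quasi-isogenies}

Let $Z_m$ be the $m$-th infinitesimal neighborhood of $Z$ in $\cX$. For a scheme $S$ over some $Z_m$, let $\widetilde T(S)$ be the set of quasi-isogenies $\XX\to\cG_S$ modulo $p$.

\begin{prop}\label{torsor}
The functor $\widetilde T\to\fX$ is a $U$-torsor for the pro-\'etale topology.
\end{prop}

\begin{proof}
By rigidity of quasi-isogenies we may work over $Z$. For any homomorphism $\rho:\XX\to G$ over a $k$-algebra, functoriality of $V$ gives
\begin{equation}\label{verschiebung}
p^j\rho=V_G^{2j}\circ\rho^{(p^{2j})}.
\end{equation}
For $G=\XX$ this reads $\rho=\rho^{(p^2)}$, so each truncation of $\rho$ is locally constant. Thus the sheaf of self-quasi-isogenies of $\XX$ is the sheaf of continuous maps to $U$. It remains to find local sections of $\widetilde T$.

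Over a perfect base on which all geometric fibers are isogenous to $\XX$, a quasi-isogeny from $\XX$ exists pro-\'etale locally (\cite{CS}, Proposition 4.3.13; a similitude of $\XX$ removes the scalar in the polarization). So there is a pro-\'etale cover $\Spec R\to Z$, with $R$ reduced, and a section of $\widetilde T$ over $R^{perf}$. It suffices to show that for any homomorphism $\rho:\XX\to\cG$ over $R^{perf}$, the homomorphism $p\rho$ is defined over $R$.

At a geometric point of $Z$, Proposition \ref{hasse} gives, for $j\ge1$,
$$pu^jD_0\subset u^{j-1}P\subset D_0,\qquad pu^jD_1=pV^{-1}u^jP\subset FD_0\subset D_1.$$
So $v_j:=p^{1-j}V_{\cG}^{2j}$ is an isogeny at every point. Being an isogeny is a closed condition (\cite{RZ}, Proposition 2.9), hence $v_j$ is an isogeny over $R$. By (\ref{verschiebung}), $p\rho=v_j\circ\rho^{(p^{2j})}$. For fixed $m$, the restriction of $\rho$ to the $p^m$-torsion is defined over $R^{1/p^{2j}}$ for some $j$. The restriction of $\rho^{(p^{2j})}$, and with it that of $p\rho$, is then defined over $R$.
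\end{proof}

The quotient $T=U(1)\backslash\widetilde T$ is a $J$-torsor over $\fX$. Sending $\rho$ to $(\cG,\rho)$ defines a $J$-equivariant morphism
$$\dev:T\to\cN,$$
the \emph{developing map}. For a bounded subscheme $Y$, we write $T_Y$ and $\widetilde T_Y$ for its preimages.

If $K\subset J$ is compact and open, then $K\backslash T$ is a locally constant pro-\'etale sheaf on each $Z_m$. By (\cite{BS}, Lemma 7.3.9) it is represented by an \'etale $Z_m$-scheme satisfying the valuative criterion of properness.

\begin{prop}\label{covering}
Let $Y\subset\cN$ be bounded, and let $K\subset J$ be a compact open subgroup fixing $Y$ pointwise. Then $K\backslash T_Y\to Y$ is finite \'etale.
\end{prop}

\begin{proof}
A point of $\widetilde T_Y$ is a triple $(y,x,\alpha)$, where $y=(G_y,\rho_y)$ is a point of $Y$, $x$ is a point of $\cX$, and $\alpha:G_y\to\cG_x$ is an isomorphism. So $\widetilde T_Y$ is the limit of the schemes of isomorphisms between the truncations, which are affine over $Y\times\cX$. In particular it is a quasi-compact scheme, and it lies over some $Z_m$.

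It follows that $K\backslash T_Y$ is a quasi-compact closed subscheme of $(K\backslash T)\times_{\fX}Z_m$. It is thus of finite type over $Z_m$, and proper by the valuative criterion. Hence it is proper over $Y$.

Take a $k$-point of $K\backslash T_Y$ and lift it to $(y,x,\alpha)\in\widetilde T_Y(k)$. The two points have the same deformations over Artin local $W$-algebras, because $\widetilde T_Y\to K\backslash T_Y$ is pro-\'etale. By (\ref{versal}), every deformation of $y$ extends uniquely to a deformation of $(y,x,\alpha)$. So $K\backslash T_Y\to Y$ induces isomorphisms on complete local rings at closed points. It is therefore \'etale, and being proper it is finite.
\end{proof}

\subsection{$p$-adic uniformization}

Fix $t\in T(k)$, with image $z\in Z(k)$. Since $Z$ is connected, the pointed torsor $(T,t)$ corresponds to a continuous homomorphism
$$\pi_1^{pro\acute{e}t}(Z,z)\to J,$$
see (\cite{BS}, \S7.4) and (\cite{CS}, Remark 4.3.14).

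\begin{mydef}
The \emph{holonomy group} $H\subset J$ is the closure of the image of this homomorphism.
\end{mydef}

Changing $t$ conjugates $H$. The connected components of $K\backslash T$ are indexed by $K\backslash J/H$. Passing to the limit over $K$ gives a continuous $J$-equivariant map $T\to J/H$. Let $\widetilde{\cN}$ be its fiber through $t$, that is, the limit of the connected components of the $K\backslash T$ containing the image of $t$.

\begin{thm}\label{uniformization}
The space $\widetilde{\cN}$ is an $H$-torsor over $\fX$, so that
$$\fX\cong H\backslash\widetilde{\cN}.$$
The $H$-equivariant map $\dev:\widetilde{\cN}\to\cN$ is surjective, and pro-finite \'etale over every bounded subscheme. It is finite \'etale if and only if $H$ is discrete.
\end{thm}

\begin{proof}
By construction, $\widetilde{\cN}$ is a reduction of the $J$-torsor $T$ to $H$. Let $Y$ be a connected bounded subscheme containing $\dev(t)$, and let $K$ fix $Y$ pointwise. Then $(K\cap H)\backslash\widetilde{\cN}_Y$ is a non-empty open and closed subscheme of $K\backslash T_Y$. By Proposition \ref{covering}, it is a surjective finite \'etale cover of $Y$. The limit of these covers is $\widetilde{\cN}_Y$. It is finite over $Y$ exactly when $K\cap H$ is finite, that is, when $H$ is discrete.
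\end{proof}

\begin{rem}
Taking for $Y$ the irreducible components of $\cN_{red}$ shows that $Z$ has pure dimension $\lfloor n/2\rfloor$. Each component of $Z$ is the image, under a finite unramified map, of a finite \'etale cover of a Deligne-Lusztig variety.
\end{rem}

\section{The holonomy group}

We first show that $H$ is discrete or open, and then relate the two cases to the lattice $\Gamma$.

\subsection{An invariant measure}

\begin{thm}\label{dichotomy}
The holonomy group is either a lattice in $J$ or an open subgroup of finite index.
\end{thm}

\begin{proof}
Fix a Haar measure on $J$. Let $B\subset J/H$ be a subset that is stable under some open subgroup, and let $T^B\subset T$ be its preimage. Choose a non-empty connected bounded $Y\subset\cN$, and a compact open subgroup $K$ that preserves $B$ and fixes $Y$ pointwise. By Proposition \ref{covering} we may define
$$\mu(B)=\mathrm{vol}(K)\cdot\deg\big(K\backslash T^B_Y\to Y\big).$$
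This does not depend on $K$, because $J$ acts freely on $T$. It does not depend on $Y$, because $\cN$ is connected. An element $g\in J$ carries the cover attached to $(B,Y,K)$ to the one attached to $(gB,gY,gKg^{-1})$. As $J$ is unimodular, $\mu(gB)=\mu(B)$.

The function $\mu$ is additive, it is positive on the $K$-orbit of the base point, and $\mu(J/H)<\infty$. Its restriction to compact open subsets therefore defines a non-zero finite invariant Radon measure on $J/H$.

Now $J$ has finite index in the $\QQ_p$-points of an isotropic absolutely simple group. By the Borel density theorem (\cite{Wang}; \cite{Margulis}, \S II.4), a closed subgroup of finite covolume in such a group is Zariski dense. So the Lie algebra of $H$ is an ideal in the simple Lie algebra of $J$. If it is zero, $H$ is a lattice. Otherwise $H$ is open, and the discrete space $J/H$ is finite because it has finite measure.
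\end{proof}

\subsection{Algebraization of Hecke correspondences}

Let $\cM$ be the rigid generic fiber of $\cN$. We recall two constructions from (\cite{RZ}, Chapter 5). First, $\rho$ trivializes the flat bundle $M$ on $\cM$, and the line $L$ defines an \'etale $J$-equivariant period map
$$\pi:\cM\to\mathbb{P}^n.$$
The action of $J$ on $\mathbb{P}^n$ is projective linear and faithful.

Second, for $r\ge0$ let $\pi_1:\cM_r\to\cM$ be the finite \'etale cover classifying self-dual $\ZZ_{p^2}$-lattices $\Lambda$ in the rational Tate module of $G$ with $p^rT_pG\subset\Lambda$. Such a lattice is the Tate module of a unitary $p$-divisible group $G'$ equipped with a quasi-isogeny $\beta:G\to G'$, and $p^r\beta^{\pm1}$ are isogenies. The pair $(G',\beta\rho)$ defines a second finite \'etale map $\pi_2:\cM_r\to\cM$. Both maps are $J$-equivariant, and $\pi\circ\pi_1=\pi\circ\pi_2$.

\begin{thm}\label{criterion}
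If $H$ is discrete, then $\Gamma$ is arithmetic.
\end{thm}

\begin{proof}
By Theorem \ref{uniformization}, $\widetilde{\cN}$ is a formal scheme which is finite \'etale over $\cN$ and \'etale over $\fX$. Let $\widetilde{\cM}$ be its generic fiber, and $q:\widetilde{\cM}\to\cX^{rig}$ the induced \'etale map. Put
$$\widetilde{\cM}_r=\widetilde{\cM}\times_{\cM,\pi_1}\cM_r\times_{\pi_2,\cM}\widetilde{\cM}.$$
The group $H$ acts diagonally on $\widetilde{\cM}_r$. The two projections to $\widetilde{\cM}$ are equivariant and finite \'etale of constant degree. Let $q_1,q_2:\widetilde{\cM}_r\to\cX^{rig}$ be their composites with $q$.

Identify $\cX_C$ with $X$. Let $\Omega$ be a connected component of $\widetilde{\cM}_{r,C}$, and let $S\subset X\times X$ be the Zariski closure of $(q_1,q_2)(\Omega)$.

\begin{claim}\label{algebraic}
The variety $S$ is irreducible of dimension $n$ and dominates both factors.
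\end{claim}

\begin{proof}[Proof of Claim]
Since $\pi_1$ and $\pi_2$ are \'etale, we have $\pi_1^*\omega_{\cM}=\omega_{\cM_r}=\pi_2^*\omega_{\cM}$. By naturality of the Kodaira-Spencer map, this identification is the one that $\beta$ induces on $L^N\otimes(\det M)^{-1}$. As $p^r\beta^{\pm1}$ are isogenies, the two norms on $\omega_{\cM_r}$ coming from the formal model $\cN$ differ by a factor of at most $p^{2rN}$.

Let $s\in H^0(\cX,\cL)$. By the above, $q_2^*s$ is a bounded section of $q_1^*\cL$. Form its characteristic polynomial along the first projection $\widetilde{\cM}_r\to\widetilde{\cM}$. The coefficients $a_j$ are bounded $H$-invariant sections of $q^*\cL^j$.

On the generic fiber of a formally smooth formal scheme that is locally formally of finite type over $W$, the functions bounded by $1$ are the formal functions (\cite{dJ}, Theorem 7.4.1). So after multiplication by a power of $p$, each $a_j$ extends to $\widetilde{\cN}$, and then descends to $\fX$. By Proposition \ref{lefschetz}, $a_j$ comes from $H^0(\cX,\cL^j)[\frac1p]$.

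The meromorphic functions on the smooth connected space $\Omega$ form a field, so $S$ is irreducible. It dominates both factors because the $q_i$ are \'etale. For a non-zero section $s_0$ of $\cL$, we have just seen that $q_2^*s/q_1^*s_0$ is algebraic over $q_1^*\CC(X)$. Since $\cL$ is very ample, the function field of $S$ is algebraic over that of the first factor.
\end{proof}

\begin{claim}\label{modular}
The variety $S$ is the image of the graph of an automorphism $g$ of $\BB$ that commensurates $\Gamma$.
\end{claim}

\begin{proof}[Proof of Claim]
Choose $w\in\Omega(C)$ whose image $(x_1,x_2)$ is a smooth point of $S$. By Claim \ref{algebraic}, the formal neighborhood of $w$ in $\Omega$ is identified with that of $(x_1,x_2)$ in $S$. Let $d_i$ be a local inverse of $\BB\to X$ at $x_i$.

Over the complete local rings of $\widetilde{\cN}$ at closed points, the $U(1)$-torsor $\widetilde T\to T$ is trivial. So the $p$-divisible groups pulled back from $\fX$ and from $\cN$ are isomorphic there. Hence the triples $(M,\nabla,L)$ of $X$ and of $\cM$ agree on the formal neighborhood of any $C$-point of $\widetilde{\cM}$. On the formal neighborhood of $w$, the map $d_i\circ q_i$ therefore equals $\pi\circ\pi_i$ up to a projective transformation. Since $\pi\circ\pi_1=\pi\circ\pi_2$, there is $g\in PGL_N(\CC)$ such that
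$$d_2\circ pr_2=g\circ d_1\circ pr_1$$
on the formal neighborhood of $(x_1,x_2)$ in $S$. Both sides are holomorphic, so the identity holds on a complex analytic neighborhood.

Let $S'\to S$ be a resolution of singularities, and let $\widetilde{S}$ be the universal cover of $S'$. Lift the two projections $f_i:S'\to X$ to maps $F_i:\widetilde S\to\BB$ extending $d_i\circ pr_i$. By analytic continuation, $F_2=g\circ F_1$.

Each $F_i$ is surjective. Indeed, $\widetilde S$ covers a connected component of $S'\times_{f_i,X}\BB$, and this component is proper and generically finite over $\BB$. Hence $g\BB=\BB$, so $g\in PU(n,1)$. Equivariance of the $F_i$ gives $f_{2*}(\gamma)=gf_{1*}(\gamma)g^{-1}$ for $\gamma\in\pi_1(S')$. The images of $f_{1*}$ and $f_{2*}$ have finite index in $\Gamma$, so $g$ commensurates $\Gamma$. Finally, $S$ is the image of $(F_1,F_2)(\widetilde S)$, which is the graph of $g$.
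\end{proof}

Suppose now that $\Gamma$ is not arithmetic. By Theorem \ref{margulis}, its commensurator $\Gamma^c$ contains it with finite index. By Claim \ref{modular}, for every $r$ and every $w\in\widetilde{\cM}_r(C)$, the points $q_1(w)$ and $q_2(w)$ lie in the same fiber of the finite map $X\to\Gamma^c\backslash\BB$.

The group $H$ is countable, and the fixed points of its non-trivial elements in $\mathbb{P}^n(C)$ lie in countably many proper linear subspaces. These do not cover the open image of $\pi$. So we may choose $y=(G,\rho)\in\cM(C)$ such that $\pi(y)$ has trivial stabilizer in $H$.

The rational Tate module of $G$ is an isotropic Hermitian space, so it contains infinitely many self-dual lattices. By rigidity of quasi-isogenies, they give pairwise distinct points $y_1,y_2,\ldots\in\cM(C)$, all with period $\pi(y)$. Choose lifts $\tilde y,\tilde y_j\in\widetilde{\cM}(C)$. All the points $q(\tilde y_j)$ lie in the finite fiber through $q(\tilde y)$. Hence $q(\tilde y_i)=q(\tilde y_j)$ for some $i\ne j$.

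Since $\widetilde{\cN}\to\fX$ is an $H$-torsor, $\tilde y_j=h\tilde y_i$ for some $h\in H$. Then $h$ fixes $\pi(y)$, so $h=1$ and $y_i=y_j$. This is a contradiction.
\end{proof}

Theorems \ref{dichotomy} and \ref{criterion} together prove Theorem \ref{introC}(i).

\subsection{Arithmetic lattices}

It remains to check that our construction recovers a discrete group in the classical situation.

\begin{prop}\label{converse}
Let $\Gamma$ be arithmetic. For a suitable choice of the ring $A$ in Section \ref{spread} and all $p$ in a subset of $\mathcal{P}$ of positive density, the holonomy group of the model of Theorem \ref{existence} is a lattice.
\end{prop}

\begin{proof}
The lattice $\Gamma$ arises from a central simple algebra with an involution of the second kind over a CM field $E$, of signature $(n,1)$ at one archimedean place and definite at the others. So $X$ has a connected finite \'etale cover $X'$ which also covers a component of a Shimura variety of PEL type. Enlarge $A$ so that both covering maps, and the universal abelian scheme with its additional structure, are defined over $A$. We keep those large primes whose Frobenius in the Galois closure of $E\mathbb{E}$ is complex conjugation. Then $E\otimes\QQ_p$ is a product of copies of $\QQ_{p^2}$.

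The $p$-divisible group of the abelian scheme over $\cX'$ splits accordingly. By Morita equivalence, the factor belonging to the indefinite place gives a unitary $p$-divisible group $\cG'$, and $(\cX',\cG')$ is a versal model of $X'$ for large $p$. The other factors have definite signature and are supersingular everywhere. So the supersingular locus of $\cG'$ is the preimage of the basic locus. By the uniformization (\ref{classical}) of Rapoport and Zink, the holonomy group of $\cG'$ is discrete.

We compare $\cG'$ with the pullback of $\cG$ to $\cX'$, which is also a versal model. Let $M'$ and $M$ be their flat bundles. The flat bundles of algebras $\End(M)$ and $\End(M')$ are isomorphic over $C$. They have no non-trivial automorphisms, because $\pi_1(X')$ has trivial centralizer in $PGL_N$. Hence the isomorphism descends to $\Qb$, and it respects the Frobenius structures given by conjugation with $F^2$.

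The supersingular locus is the locus where this $F^2$-isocrystal has all slopes zero, so it is the same for $\cG$ and $\cG'$. On it, the $F^2$-invariants form the local system associated with the torsor $T$ and the adjoint representation of $J$. This representation is a closed embedding, so the holonomy group of $(\cX',\cG)$ is discrete too. It has finite index in the holonomy group $H$ of $(\cX,\cG)$. Thus $H$ is discrete, and it is a lattice by Theorem \ref{dichotomy}.
\end{proof}

\end{document}
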